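# Quadratic Euler characteristics and Galois representations: a proof of Saito's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove T. Saito's conjecture relating the Hasse–Witt invariant of the de Rham cohomology of a smooth proper variety to the second Stiefel–Whitney class of its ℓ-adic cohomology, over every field of characteristic different from 2 and ℓ. In characteristic zero we prove a formula for the Stiefel–Whitney classes of all degrees. It follows that the quadratic Euler characteristic of a smooth proper variety over a global field of characteristic not 2 is determined by point counts.

## 1. Introduction

Eisenbud asked for a topological or cohomological meaning of the quadratic form attached to an isolated zero over an arbitrary field $k$. Kass and Wickelgren [KW] identified this form with the local $\mathbb A^1$-degree. On a smooth proper variety $X$, the local degrees of a vector field with isolated zeros add up to the quadratic Euler characteristic $\chi(X)\in GW(k)$. Its rank is the usual Euler characteristic, and its signatures are the Euler characteristics of the real loci. We show that its cohomological invariants $hw_i$ are computed by the Galois action on étale cohomology.

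Let $\operatorname{char}k\ne2,\ell$. Write $\Gamma=\Gamma_k$ for the absolute Galois group, $H^i(k)=H^i(\Gamma,\mathbb Z/2)$, and $(a)\in H^1(k)$ for the class of $a\in k^\times$. Let $U(k)$ be the multiplicative group $1+\prod_{i>0}H^i(k)$. The total Hasse–Witt class is the homomorphism
$$hw:GW(k)\to U(k),\qquad \langle a\rangle\mapsto1+(a).$$

Let $X$ be smooth and proper of pure dimension $n$. By definition, $\chi(X)$ is the Euler characteristic of the dualizable object $\Sigma^\infty X_+$ of the stable motivic homotopy category $SH(k)$. If $n$ is odd, it is a multiple of the hyperbolic plane $\mathbb H$. If $n=2m$, then
$$\chi(X)=[H^n_{dR}(X)]+r\,\mathbb H,\qquad r=\sum_{q<n}(-1)^q\dim H^q_{dR}(X),$$
where $H^n_{dR}$ carries the intersection form. See [LR], and [DJK, BW] for proper varieties.

For $n=2m$ we use the following notation.

* $sw_\ell(X)\in U(k)$ is the total Stiefel–Whitney class (§2) of the virtual orthogonal representation $\sum_q(-1)^qH^q(X_{\bar k},\mathbb Q_\ell(m))$.
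* $d_X$ is the determinant of the form on $H^n_{dR}(X)$.
* $\eta_X=\sum_{q<m}(-1)^q(m-q)\,\chi(X,\Omega^q_X)$.
* $c_\ell\in H^2(k)$ is the obstruction to a square root of the ℓ-adic cyclotomic character. Over $\mathbb Q$ it is ramified exactly at $\ell$ and $\infty$, so $c_2=(-1)^2$. It vanishes in positive characteristic.

Consider the identity
$$sw_\ell(X)=hw\big(\langle(-1)^m\rangle\chi(X)\big)\cdot\big(1+(2)(d_X)+\eta_X(c_\ell+c_2)\big).\tag{★}$$
Its degree 2 part is Saito's conjecture [Sa2, Conjecture 2.3], in the equivalent form given in [Sa2, Corollary 2.11].

### Previously known results

For $n=0$, degree 2 of (★) is Serre's formula for trace forms [Se], and the higher degrees are due to Kahn [Ka]. For projective $X$, degree 1 is Saito's determinant formula [Sa1]. Saito proved degree 2 in the following cases [Sa2, Theorem 2.5]:

1. $k$ is $p$-adic, $p\ne2,\ell$, and $X$ has a regular projective model whose special fibre has at worst nodes.
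2. $k$ is finite and unramified over $\mathbb Q_\ell$, $\ell>n+1$, and $X$ has good reduction.
3. $k=\mathbb R$ and $X$ is projective.
4. $k\supset\overline{\mathbb Q}$.
5. $X$ is a hypersurface in projective space and $\ell>n+1$.

Related Tannakian comparison formulas are in [CM]. To my knowledge the conjecture was open even for surfaces over $\mathbb Q$.

### New results

**Theorem A.** Saito's conjecture is true. More precisely, (★) holds in degrees $\le2$ for every field $k$ of characteristic $\ne2,\ell$ and every smooth proper $X/k$ of even dimension.

**Theorem B.** If $\operatorname{char}k=0$, then (★) holds in all degrees.

I do not prove (★) in degrees $\ge3$ in positive characteristic.

**Corollary C.** Let $X,Y$ be smooth proper varieties of the same dimension over a global field of characteristic $\neq2$. If their reductions have the same number of rational points at almost all places, then $\chi(X)=\chi(Y)$ in $GW(k)$.

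In dimension zero this is Perlis's theorem on arithmetically equivalent fields [Pe].

*Proof.* By the trace formula and Chebotarev's theorem, the virtual 2-adic cohomology representations agree. So the ranks agree, which suffices in odd dimension. In even dimension, take $\ell=2$ in (★). Since $(2)(d_X)=(2)\,sw_1$, the classes $hw_1$ and $hw_2$ agree. At a real place the total class $hw$ and the rank determine the signature. Now apply the Hasse–Minkowski theorem. ∎

The theorems also compute the invariants of the $\mathbb A^1$-Milnor numbers of [KW] in a fibration. Let $X$ be smooth projective of dimension $2m>0$, and let $f:X\to\mathbb P^1$ have finitely many critical points and smooth fibre $X_\infty$. The quadratic Riemann–Hurwitz formula [Le, BW] gives
$$\sum_x\mu_x^{\mathbb A^1}(f)=\chi(X)-\operatorname{rank}\chi(X_\infty)\cdot\mathbb H .$$
Thus (★) expresses the Hasse–Witt classes of this sum through étale cohomology.

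### Method

In characteristic zero, we show that the defect in (★) is constant in linear systems and additive on divisors. The local input is the $\mathbb A^1$-Milnor number of a node. Resolution of singularities then forces the defect to vanish. This combines the use of unramified classes, as in [GMS, Sa2], with double point degenerations and projections to hypersurfaces, as in algebraic cobordism [LM, LP].

In characteristic $p$ we argue differently. Drinfeld's independence theorem reduces the problem to $\ell=2$. We then compare both sides in the algebraic $K$-theory of the sphere spectrum, in the spirit of Dwyer–Weiss–Williams [DWW]. The use of an invariant Wu class follows Elsenhans–Jahnel [EJ].

## 2. Characteristic classes

We use the identities $(a)^2=(-1)(a)$ and $(2)(-1)=(2)^2=0$. Put
$$\widetilde w(q)=hw(q)\,\big(1+(2)\,hw_1(q)\big).$$
This is a homomorphism $GW(k)\to U(k)$, and
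$$\widetilde w\langle2b\rangle=(1+(2))(1+(b)),\qquad \widetilde w(2\langle a\rangle)=1+(-1)(a).\tag{1}$$

Put $u=c_\ell+c_2$. In characteristic zero it comes from a class over $\mathbb Q$ that vanishes over $\mathbb R$. Since $H^i(\mathbb Q)=H^i(\mathbb R)$ for $i\ge3$, we have
$$u\cdot(-1)=u\cdot(2)=u^2=0.\tag{2}$$
The right side of (★) is therefore $\widetilde w(\langle(-1)^m\rangle\chi(X))\,(1+u)^{\eta_X}$.

We now define $sw$ in all degrees. Let $C=\mathbb C_\ell$. For a profinite set $T$, let $\mathcal C(T,C)$ be the ring of continuous functions. The connected components of its spectrum are indexed by $T$. They are the spectra of the rings of germs, which are strictly henselian local rings. Hence
$$R\Gamma_{\text{ét}}(\operatorname{Spec}\mathcal C(T,C),\mathbb Z/2)=\mathcal C(T,\mathbb Z/2).$$

Let $G$ be a linear algebraic group over $C$. A continuous homomorphism $\rho:\Gamma\to G(C)$ gives a map of simplicial schemes $\operatorname{Spec}\mathcal C(\Gamma^\bullet,C)\to B_\bullet G$. It therefore gives a ring homomorphism
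$$\rho^*:H^*(BG,\mathbb Z/2)\to H^*(k),$$
natural in $G$ and $\Gamma$. After choosing $C\cong\mathbb C$, the source is the cohomology of $BG_c$, where $G_c$ is a maximal compact subgroup of $G(\mathbb C)$.

For $G=O_N$, define $sw(\rho)=\rho^*(1+w_1+w_2+\cdots)$. Then $sw_1$ is the determinant. The class $sw_2$ is the obstruction to lifting to the Clifford double cover used in [Sa2], because the two universal classes agree on the diagonal subgroup.

Let $R(\Gamma)$ be the Grothendieck ring of continuous representations over $C$, with relations from exact sequences. Let $RO(\Gamma)$ be the subgroup generated by orthogonal representations. It consists of the self-dual elements in which each symplectic irreducible has even multiplicity. In particular, membership in $RO$ is unaffected by inflation from a quotient group.

**Lemma 1.** The class $sw$ extends to a homomorphism $RO(\Gamma)\to U(k)$.

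*Proof.* Given a relation among finitely many orthogonal representations, let $G$ be the Zariski closure of the image of $\Gamma$ in their sum. The relation holds for $G$, hence for $G_c$. An orthogonal representation of $G_c$ is the complexification of a real one, and real representations of $G_c$ are determined by their characters. Now apply the Whitney formula on $BG_c$. ∎

Write $\psi_a$ for the quadratic character attached to $a$, and $\lambda=[\mathbb Q_\ell(-1)]$. For a character $\psi$, the class $sw_2(\psi+\psi^{-1})$ is the obstruction to a square root of $\psi$. Hence
$$sw(\psi_a)=1+(a),\qquad sw\big(\psi_a(\lambda^j+\lambda^{-j})\big)=1+(-1)(a)+jc_\ell.\tag{3}$$

## 3. Degenerations

In §§3–4 all fields have characteristic zero. Put
$$\mathcal R(k)=R(\Gamma_k)\times GW(k)\times\mathbb Z[y^{\pm1}],\qquad L=(\lambda,\langle-1\rangle,y).$$
For $X$ smooth and proper, put $e(X)=\sum(-1)^q[H^q(X_{\bar k},\mathbb Q_\ell)]$ and
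$$[X]=\Big(e(X),\ \chi(X),\ \sum_p(-1)^p\chi(X,\Omega^p)y^p\Big)\in\mathcal R(k).$$
The standard projective bundle and blow-up formulas hold in each component:
$$[\mathbb P(E)]=(1+\dots+L^{r-1})[Z],\qquad[\mathrm{Bl}_ZX]=[X]+(L+\dots+L^{c-1})[Z].\tag{4}$$
Here $E$ has rank $r$ over $Z$ in the first formula, and $Z\subset X$ is smooth of codimension $c$ in the second.

We use the quadratic Poincaré–Hopf formula in the following form. Let $X$ be smooth projective of even dimension, and let $M$ be the square of a line bundle. If $\theta\in H^0(\Omega_X\otimes M)$ has only simple zeros, then
$$\chi(X)=\sum_{\theta(x)=0}\operatorname{Tr}_{k(x)/k}\langle J_\theta(x)\rangle\quad\text{in the Witt ring }W(k).\tag{5}$$
Here $J_\theta=\det(\partial_j\theta_i)$, where the $\theta_i$ are the components of $\theta$ in a local frame of $\Omega_X$ and the $\partial_j$ form the dual frame. Formula (5) combines Levine's Gauss–Bonnet theorem and his formulas for dual and twisted bundles [Le] with the local index formula [KW, BW].

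**Proposition 2.** Let $F=k((t))$. Let $\mathcal X$ be regular, flat and projective over $k[[t]]$, with generic fibre $X_F$ of pure dimension $d$ and special fibre $X_0$.

(a) If $X_0$ is smooth, then $[X_F]=[X_0]$ in $\mathcal R(F)$.

(b) If $X_0=D_1+D_2$, with $D_1,D_2$ smooth and meeting transversally in $D_{12}$, then
$$[X_F]=[D_1]+[D_2]-(1+L)[D_{12}].$$

(c) Suppose the only singularity of $X_0$ is one rational node. If $d$ is odd, then $[X_F]\in\mathcal R(k)$. If $d=2m$, there is $b\in F^\times$ such that
$$L^{-m}[X_F]-(\psi_b,\langle2b\rangle,0)\in\mathcal R(k).$$

*Proof.* We treat the three components separately.

*The ℓ-adic component.* Part (a) is smooth proper base change. In (b), the nearby cycle sheaves are $\mathbb Q_\ell$ on $X_0$ in degree 0 and $\mathbb Q_\ell(-1)$ on $D_{12}$ in degree 1. This gives the formula.

In (c), choose formal coordinates with $t=\sum_{i=0}^da_ix_i^2$ and $a_i\in k^\times$. By [SGA7, Exposé XV], $e(X_F)=e(X_0)+(-1)^d\Phi$, where the vanishing cycle space $\Phi$ has rank one. It is unramified if $d$ is odd. If $d=2m$, then $\Phi(m)$ is the character permuting the two rulings of the quadric $\sum a_ix_i^2=tz^2$. This character is $\psi_b$, with
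$$b=(-1)^m\,t\,a_0\cdots a_d.\tag{6}$$

*The polynomial component.* Only (b) needs proof. The sheaves $\omega^p$ of relative logarithmic forms are locally free, so their Euler characteristics are constant. On $X_0$ there is an exact sequence
$$0\to\Omega^p_{D_1}(\log D_{12})(-D_{12})\to\omega^p|_{X_0}\to\Omega^p_{D_2}(\log D_{12})\to0.$$
The restriction and residue sequences now give
$$\chi(\Omega^p_{X_F})=\chi(\Omega^p_{D_1})+\chi(\Omega^p_{D_2})-\chi(\Omega^p_{D_{12}})+\chi(\Omega^{p-1}_{D_{12}}).$$

*The quadratic component.* The ranks are known from the ℓ-adic component. So we may work in the Witt ring and assume $d=2m$.

Take $M$ to be the square of a sufficiently ample bundle on $\mathcal X$. Let $\theta\in H^0(\Omega_{\mathcal X/k[[t]]}\otimes M)$ lift a general section on $X_0$. By Bertini's theorem we may assume the following.

* The zeros of $\theta$ on the smooth locus of $X_0$ are simple.
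* In (b), $\theta|_{D_{12}}$ has simple zeros, and neither $\theta|_{D_1}$ nor $\theta|_{D_2}$ vanishes at a point of $D_{12}$.
* In (c), the value of $\theta$ at the node is anisotropic for the dual of the Hessian form.

Every zero on $X_F$ specializes to a point of $X_0$. A zero in the smooth locus of $X_0$ lifts uniquely, with the same contribution to (5). This proves (a). In (b), these zeros contribute $\chi(D_1)+\chi(D_2)$. In (c), they contribute an element of $W(k)$. It remains to examine the singular points.

In (b), take formal coordinates at a closed point of $D_{12}$, with residue field $k'$, such that $t=x_1x_2$. Write
$$\theta=\alpha\,dx_1+\beta\,dx_2+\sum\gamma_i\,dz_i.$$
On the generic fibre this equals $(\alpha x_1-\beta x_2)\,dx_1/x_1+\sum\gamma_i\,dz_i$. Zeros can thus specialize only to zeros of $\theta|_{D_{12}}$. At such a point, $\alpha$, $\beta$ and $\det(\partial\gamma_i/\partial z_j)$ are units.

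The equations $\gamma_i=0$, $\alpha x_1=\beta x_2$ define a smooth formal curve with parameter $x_1$, on which $t$ has order 2. We obtain one zero on $X_F$, whose residue field $k'((x_1))$ is ramified quadratic over $k'((t))$. Using the dual frame $x_1\partial_{x_1}-x_2\partial_{x_2},\ \partial_{z_j}$, we find
$$J_\theta=2\alpha x_1\det(\partial\gamma_i/\partial z_j)+O(x_1^2).$$
This has valuation one, so it is a square times an element of trace zero over $k'((t))$. Its trace form is therefore hyperbolic. This proves (b).

In (c), choose the coordinates and the trivialization of $M$ so that $t=\sum a_ix_i^2$ and $\theta=dx_0+\sum_{i\ge1}\theta_i\,dx_i$ with $\theta_i(0)=0$. The zeros on the generic fibre are given by $\theta\wedge dt=0$, that is, by
$$g_i:=a_ix_i-a_0x_0\theta_i=0\qquad(1\le i\le d).$$
These equations define a smooth formal curve with parameter $x_0$. On it, $x_i=O(x_0^2)$ for $i\geq1$ and $t=a_0x_0^2(1+O(x_0^2))$. So there is one zero, with residue field $F'=F(\sqrt{a_0t})$.

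On the generic fibre, $\theta=-(a_0x_0)^{-1}\sum_{i\ge1}g_i\,dx_i$. Since $d$ is even, the scalar factor does not affect $J_\theta$ modulo squares. The dual frame is $\partial_j=\partial_{x_j}-(a_jx_j/a_0x_0)\partial_{x_0}$, and on the curve $\partial_jg_i=a_i\delta_{ij}+O(x_0)$. The contribution to (5) is thus
$$\langle a_1\cdots a_d\rangle\operatorname{Tr}_{F'/F}\langle1\rangle=\langle2a_1\cdots a_d\rangle+\langle2t\,a_0\cdots a_d\rangle.$$
The last term is $\langle t\rangle$ times the $\mathbb A^1$-Milnor number of the node. Multiplying it by $\langle(-1)^m\rangle$ gives $\langle2b\rangle$, with the same $b$ as in (6). ∎

## 4. Proof of Theorem B

Let $\mathcal R^+(k)$ be the group of triples $(a,q,g)\in\mathcal R(k)$ with $a\in RO(\Gamma)$ and $g(y)=g(y^{-1})$. For $g=\sum g_jy^j$, put $\eta(g)=\sum_{j<0}|j|g_j$. Define the homomorphism
$$\Delta:\mathcal R^+(k)\to U(k),\qquad\Delta(a,q,g)=sw(a)\,\widetilde w(q)^{-1}(1+u)^{\eta(g)}.$$

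For $\xi_b=(\psi_b,\langle2b\rangle,0)$, equations (1)–(3) give
$$\Delta(\xi_b)=1+(2),\qquad\Delta\big((L^j+L^{-j})\xi_b\big)=\frac{1+(-1)(b)+jc_\ell}{1+(-1)(b)+jc_2}=1+ju.\tag{7}$$
The important point is that these values do not depend on $b$. The same calculation gives
$$\Delta(1)=\Delta(L^j+L^{-j})=1.\tag{8}$$

Call $P\in\mathbb Z[L^{\pm1}]$ *$d$-admissible* if $P(L^{-1})=L^dP(L)$. Such polynomials are integer combinations of the $L^j+L^{-d-j}$ and, if $d$ is even, of $L^{-d/2}$. By Poincaré and Serre duality, $P\cdot[X]\in\mathcal R^+(k)$ whenever $X$ has pure dimension $d$.

Theorem B is the case $P=L^{-m}$ of the next statement.

**Theorem 3.** For every smooth proper $X$ of pure dimension $d$ and every $d$-admissible $P$, we have $\Delta(P[X])=1$.

We argue by induction on $d$, over all fields of characteristic zero at once. Fix $P$ and write $\delta(X)=\Delta(P[X])$.

After multiplication by $P$, the coefficient of $[Z]$ in each formula of (4) is $(\dim Z)$-admissible. The induction hypothesis therefore shows that $\delta$ is unchanged by blow-ups with smooth centres. It also shows that $\delta$ is trivial on projective bundles of positive fibre dimension. By weak factorization [AKMW], which holds over any field of characteristic zero, $\delta$ is a birational invariant.

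Let $Y$ be smooth projective of pure dimension $d+1$. Call a line bundle on $Y$ *good* if it is the cube of a very ample bundle tensored with a globally generated bundle.

**Lemma 4.** For each good $M$ there is $\delta(M)\in U(k)$ with the following property. For every extension $k'/k$ and every smooth member $G$ of $|M|$ over $k'$, we have $\delta(G)=\delta(M)$ in $U(k')$.

*Proof.* Sections of $M$ realize arbitrary 2-jets at one geometric point, and arbitrary 1-jets at two distinct geometric points. So the members with a degenerate singular point, or with two singular points, form a subset of codimension at least 2 in $|M|\cong\mathbb P^N$. The universal divisor is smooth over $k$.

Consequently Proposition 2(a) or 2(c) applies over the completed local ring at each codimension one point of $|M|$. Let $G_{\rm gen}$ be the generic member. By (7), the image of $\delta(G_{\rm gen})$ in each such completion comes from the residue field. All its residues therefore vanish. A class in $H^i(k(\mathbb P^N))$ with no residues is constant [GMS, Part I, Theorem 10.1]. Define $\delta(M)=\delta(G_{\rm gen})\in U(k)$.

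Now choose local parameters $t_1,\dots,t_N$ at the $k'$-point $G$. Repeated use of Proposition 2(a) gives $[G_{\rm gen}]=[G]$ over $k'((t_1))\cdots((t_N))$. Since $H^*(k')$ injects into the cohomology of this field, $\delta(G)=\delta(M)$. ∎

**Lemma 5.** There is a homomorphism $\delta_Y:\operatorname{Pic}(Y)\to U(k)$ such that $\delta_Y(\mathcal O(D))=\delta(D)$ for every smooth divisor $D\subset Y$.

*Proof.* Suppose $M$ and $M(D)$ are good. Choose smooth $H\in|M|$ and $G\in|M(D)|$ such that $D+H+G$ has simple normal crossings. Let $Y'$ be the blow-up of $Y$ along $D\cap G$, with strict transforms $D',H',G'$. Then
$$D'\cong D,\qquad H'=\mathrm{Bl}_{D\cap H\cap G}H,\qquad D'\cap G'=\emptyset,\qquad D'+H'\sim G'.$$

Consider the family $s_{D'}s_{H'}=t\,s_{G'}$ in $Y'_{k[[t]]}$. Near $D'\cap H'$ the section $s_{G'}$ is a unit, so the local equation is $x_1x_2=t$. At all other points of the special fibre the family is smooth. Thus it satisfies the hypotheses of Proposition 2(b).

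Its generic fibre is the blow-up of a smooth member of $|M(D)|$ along the Cartier divisor $D\cap G$. So it is isomorphic to that member. The polynomial $(1+L)P$ is $(d-1)$-admissible. Hence Lemma 4, Proposition 2(b) and the induction hypothesis give
$$\delta(M(D))=\delta(D')\,\delta(H')=\delta(D)\,\delta(M).\tag{9}$$

Taking $D$ in a good linear system shows that $\delta$ is multiplicative on good bundles. Every line bundle is a difference of good ones, so $\delta$ extends to a homomorphism $\delta_Y$. For an arbitrary smooth $D$, equation (9) gives $\delta_Y(\mathcal O(D))=\delta(D)$. ∎

*Proof of Theorem 3.* If $d=0$, embed $X$ in $\mathbb P^1$. Lemma 5 and (8) give $\delta(X)=\delta(\operatorname{Spec}k)^{\deg X}=1$.

Let $d>0$. We may assume that $X$ is connected. By the primitive element theorem, it is birational to a hypersurface in $\mathbb P^{d+1}$. Hironaka's embedded resolution gives a sequence of blow-ups with smooth centres, $Y\to\mathbb P^{d+1}$, such that the strict transform $X'$ and all exceptional prime divisors are smooth.

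The group $\operatorname{Pic}(Y)$ is generated by the exceptional prime divisors and the pullback of a general hyperplane. Each exceptional divisor is birational to a projective bundle of positive fibre dimension over a smooth projective centre. The pullback of a general hyperplane is smooth and birational to $\mathbb P^d$. So $\delta_Y$ is trivial on generators, and
$$\delta(X)=\delta(X')=\delta_Y(\mathcal O(X'))=1.\qquad∎$$

## 5. Proof of Theorem A in positive characteristic

Let $\operatorname{char}k=p\ne2,\ell$. Then $u=0$ and $(-1)^2=0$. In this section all classes in $U(k)$ are truncated above degree 2. We must prove
$$sw_\ell(X)=\widetilde w\big(\langle(-1)^m\rangle\chi(X)\big).\tag{10}$$
Both sides commute with field extension, so we may assume $k$ is finitely generated.

We will twice use the identity
$$sw(\psi_a+\psi_b+\psi_{ab})=1+(-a)(-b).\tag{11}$$
By Merkurjev's theorem, the symbols $(-a)(-b)$ generate $H^2(k)$.

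### 5.1. Reduction to ℓ = 2

Let $S$ be a smooth connected variety over $\mathbb F_p$. The semisimple lisse $\overline{\mathbb Q}_\ell$-sheaves on $S$ whose Frobenius eigenvalues are Weil numbers are the representations of a pro-reductive group $\hat\Pi^{\rm mot}_\ell$. Drinfeld proves that, after identifying coefficient fields, these groups are isomorphic for all $\ell\ne p$, compatibly with Frobenius classes [Dr, Theorem 1.4.1, §1.7 and §6].

**Lemma 6.** The truncated class $sw_\ell(X)$ is independent of $\ell\ne p$.

*Proof.* The determinant, and the contribution of the cohomology outside degree $n$, are independent of $\ell$ by [Sa2, Lemmas 2.1 and 2.10]. It remains to treat the semisimplification $V_\ell$ of $H^n(X_{\bar k},\mathbb Q_\ell(m))$, which is orthogonal.

Spread $X$ out over a variety $S$ with function field $k$. By [De], the Frobenius polynomials of $V_\ell$ are rational and independent of $\ell$, and their roots are Weil numbers of weight zero.

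By (11), there is a sum $B$ of quadratic characters with $sw(V_2\oplus B)=1$. After shrinking $S$, the representation $V_2\oplus B$ lifts to $\rho:\pi_1(S)\to\mathrm{Spin}(\overline{\mathbb Q}_2)$. The Zariski closure of its image is reductive.

In any representation of $\mathrm{Spin}$, the square of a Frobenius eigenvalue of $\rho$ is a monomial in the eigenvalues on $V_2\oplus B$. These eigenvalues are therefore Weil numbers of weight zero. So $\rho$ factors through $\hat\Pi^{\rm mot}_2$.

Drinfeld's isomorphism transports $\rho$ to a homomorphism $\pi_1(S)\to\mathrm{Spin}(\overline{\mathbb Q}_\ell)$. Its standard representation has the same Frobenius traces as $V_\ell\oplus B$. Chebotarev's theorem and Lemma 1 give $sw(V_\ell\oplus B)=1$. Hence $sw(V_\ell)=sw(V_2)$. ∎

From now on $\ell=2$. Replace $k$ by the perfect closure of the fixed field of a pro-2 Sylow subgroup of $\Gamma$. Restriction to this field is injective on $H^*(k)$. Now $\Gamma$ is a pro-2 group of finite cohomological dimension.

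### 5.2. A torsion approximation to the sphere spectrum

For a connective spectrum $E$, regarded as a constant étale sheaf, put
$$\mathbf h(E)=\pi_0R\Gamma_{\text{ét}}(k,\tau_{\le2}E).$$
This group is filtered, with successive quotients $\pi_0E$, a subgroup of $H^1(k,\pi_1E)$, and $H^2(k,\pi_2E)$. Indeed, in the descent spectral sequence the differentials leaving $H^0$ vanish, because the sheaf is constant.

Write $\mathbb S$ for the sphere spectrum and $K(-)$ for connective algebraic $K$-theory.

**Lemma 7.** There is a connective $E_\infty$-ring $A$, with $\pi_0A=\mathbb Z/2^\nu$ for some $\nu$, such that:

(i) $\tau_{\le2}K(A)\to\tau_{\le2}K(\mathbb Z/2^\nu)$ is an equivalence;

(ii) $\mathbf h(\mathbb S)\to\mathbf h(A)$ is injective on the kernel of the degree map $\mathbf h(\mathbb S)\to\mathbb Z$.

*Proof.* By [Lu, §8.1.2], the 2-completion of $\mathbb S$ is the limit of a tower of connective $E_\infty$-rings $A_j$ that are almost perfect over $\mathbb S$ and in which 2 is nilpotent. Their homotopy groups are finite.

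For $i=1,2$ we thus have $\mathbb Z/2=\pi_i\mathbb S=\varprojlim\pi_iA_j$. A continuous character of an inverse limit of finite abelian groups comes from a finite stage. So for large $j$, the maps $\pi_i\mathbb S\to\pi_iA_j$ are split injective for $i=1,2$.

Fix such a $j$ and choose $\nu$ with $2^\nu=0$ in $\pi_0A_j$. Let $A$ be the free $E_\infty$-ring with a nullhomotopy of $2^\nu$. It maps to $A_j$, so $\pi_i\mathbb S\to\pi_iA$ is split injective for $i=1,2$. The filtration of $\mathbf h$ now gives (ii).

The spectrum $A$ has a filtration with graded pieces $\operatorname{Sym}^i(\Sigma\mathbb S)$, the $i$-th being $i$-connective. The first two pieces form the Moore spectrum $\mathbb S/2^\nu$. Hence $\pi_0A=\mathbb Z/2^\nu$, and $\pi_1\mathbb S\to\pi_1A$ is surjective.

By Waldhausen [Wa, §1], $K_i(A)=K_i(\pi_0A)$ for $i\le1$, and there is a natural exact sequence
$$\pi_1A\to K_2(A)\to K_2(\pi_0A)\to0.$$
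For $\mathbb S$ the first arrow is zero, because $K_2(\mathbb S)\cong K_2(\mathbb Z)=\mathbb Z/2$ (see [Ro]). By naturality and surjectivity on $\pi_1$, it is also zero for $A$. This proves (i). ∎

### 5.3. A K-theory class that controls the Euler characteristic

Let $R$ be $A$ or $\mathbb Z/2^\nu$. For a finite étale $k$-algebra $k'$, let $\mathcal D_R(k')$ be the category of dualizable $R$-modules in hypercomplete étale sheaves of spectra on $\operatorname{Spec}k'$.

The stalk of this presheaf of categories is $\operatorname{Perf}(R)$. Indeed, mapping spectra between dualizable objects are sections of $M^\vee\otimes N$, and every perfect module gives a constant object. Since $K$-theory commutes with filtered colimits, the hypersheafification of $k'\mapsto K(\mathcal D_R(k'))$ is the constant sheaf $K(R)$. We obtain homomorphisms
$$K_0(\mathcal D_R(k))\to\mathbf h(K(R)),$$
compatible with $A\to\mathbb Z/2^\nu$.

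For a constructible $\mathbb Z_2$-complex $N$ on $\operatorname{Spec}k$, let
$$\kappa(N)\in\mathbf h(K(\mathbb Z/2^\nu))$$
be the class of $N\otimes^{\mathbf L}\mathbb Z/2^\nu$. It is additive in triangles.

Since $\Gamma$ is pro-2, every finite $\mathbb Z_2[\Gamma]$-module is filtered by trivial modules $\mathbb Z/2$. These have $\kappa=0$, being cones of $2:\mathbb Z_2\to\mathbb Z_2$. Thus $\kappa(N)$ depends only on the virtual $\mathbb Q_2$-representation defined by $N$.

By étale rigidity [Ba], there is an exact symmetric monoidal functor from $SH(k)$ to 2-complete hypercomplete étale sheaves of spectra on $\operatorname{Spec}k$. Its $\mathbb Z/2^\nu$-linearization is the usual étale realization. Tensoring with $A$ sends dualizable objects into $\mathcal D_A(k)$. On endomorphisms of the unit it gives a homomorphism
$$\epsilon:GW(k)\to\mathbf h(A).$$

For a rigid stable symmetric monoidal category $\mathcal D$, the Euler characteristic is induced by a natural map $K(\mathcal D)\to\operatorname{End}(1_{\mathcal D})$; see [HSS]. Sheafify this map for $\mathcal D_A$ and use Lemma 7(i). We obtain a homomorphism $\tau:\mathbf h(K(\mathbb Z/2^\nu))\to\mathbf h(A)$ such that
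$$\tau\big(\kappa(M_{\text{ét}})\big)=\epsilon(\chi(M)).\tag{12}$$
Here $M$ is any Tate twist of the suspension spectrum of a smooth proper variety, and $M_{\text{ét}}$ is its 2-adic realization.

### 5.4. Even lattices

A *virtual $\Gamma$-set* $Z$ is a formal difference of finite étale $k$-schemes. We write $\kappa(Z)$ and $sw(Z)$ for the classes of its virtual permutation representation.

**Lemma 8.** Let $\Lambda$ be an even unimodular $\mathbb Z_2$-lattice with a continuous isometric action of $\Gamma$. There is a virtual $\Gamma$-set $Z$ with $\kappa(\Lambda)=\kappa(Z)$ and $sw(\Lambda\otimes\mathbb Q_2)=sw(Z)$.

*Proof.* The form $Q(x)=x\cdot x/2$ is nonsingular over $\mathbb Z_2$. Its spinor norm takes values in $\mathbb Z_2^\times/\mathbb Z_2^{\times2}$. The kernel of the spinor norm on $SO(\Lambda)$ is the image of $\mathrm{Spin}(\Lambda)(\mathbb Z_2)$.

For $a\in k^\times$ and $c\in\mathbb Z_2^\times$, let $P(a,c)$ be the hyperbolic plane on which $\Gamma$ acts through $\psi_a$ by the reflection in a vector $v$ with $Q(v)=c$. Rationally this is the permutation representation $1+\psi_a$. We may therefore add such lattices, and lattices with trivial action, to $\Lambda$ without changing the assertion. We do so in four steps.

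1. Add some $P(a,1)$ to make the determinant trivial.
2. Add lattices $P(a,c)\perp P(a,1)$ to make the spinor norm trivial.
3. Add lattices $P(a,1)\perp P(b,1)\perp P(ab,1)$ to make $sw_2$ vanish, using (11). These have trivial determinant and spinor norm.
4. Add a lattice with trivial action to make $\Lambda$ split of rank $2r\ge10$.

The action now lifts to $\mathrm{Spin}_{2r}(\mathbb Z_2)$, and it suffices to show $\kappa(\Lambda)=2r$.

Put $R=\mathbb Z/2^\nu$. The class $\kappa(\Lambda)-2r\in H^2(k,K_2(R))$ is the pullback of the Steinberg extension $\mathrm{St}(R)\to SL(R)$. We show that this extension splits over $\mathrm{Spin}_{2r}(R)$.

By Stein [St], $\mathrm{Spin}_{2r}(R)$ is the quotient of the Steinberg group $\mathrm{St}(D_r,R)$ by the subgroup generated by the symbols $\{v,v'\}$ with $v,v'\in R^\times$. Index a hyperbolic basis by $\pm1,\dots,\pm r$. A root element then acts as a product of elementary matrices $e_{ij}(s)\,e_{-j,-i}(-s)$. Send it to
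$$x_{ij}(s)\,x_{-j,-i}(-s)\in\mathrm{St}(R).$$

Each defining relation of $\mathrm{St}(D_r,R)$ involves only roots in some positive system. It can therefore be checked in a unitriangular subgroup of $\mathrm{St}(R)$, which injects into $SL(R)$. So the assignment defines a homomorphism $\mathrm{St}(D_r,R)\to\mathrm{St}(R)$.

The index pairs $\{i,j\}$ and $\{-i,-j\}$ are disjoint, so the two corresponding rank one subgroups commute. Hence a symbol $\{v,v'\}$ maps to $\{v,v'\}^2$. This is trivial, because $K_2(\mathbb Z/2^\nu)$ has order at most 2. The homomorphism thus factors through $\mathrm{Spin}_{2r}(R)$, giving the splitting. ∎

**Lemma 9.** After adding a trivial representation, $H^n(X_{\bar k},\mathbb Q_2(m))$ contains a $\Gamma$-stable even unimodular lattice.

*Proof.* By Poincaré duality, $\Lambda=H^n(X_{\bar k},\mathbb Z_2(m))/\text{torsion}$ is unimodular.

The étale Wu formula expresses the middle Wu class as the reduction of a universal integral polynomial in the Chern classes of $X$; see [Ur] and [EJ, §2]. Its proof by the class of the diagonal requires only smoothness and properness; compare [Fe, §6]. We obtain a $\Gamma$-invariant $w\in\Lambda$ such that $x\cdot x\equiv x\cdot w\pmod2$ for all $x\in\Lambda$.

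Add the standard lattice $\mathbb Z_2^s$ with trivial action, and replace $w$ by $w+(1,\dots,1)$. Choose $s\ge1$ so that $w\cdot w\equiv0\pmod8$. Put
$$\Lambda_0=\{x\in\Lambda:x\cdot w\text{ is even}\},\qquad\Lambda'=\Lambda_0+\mathbb Z_2\,\tfrac w2.$$
The lattice $\Lambda'$ is $\Gamma$-stable, integral and even. Both $\Lambda$ and $\Lambda'$ contain $\Lambda_0$ with index 2, so $\Lambda'$ is unimodular. ∎

### 5.5. Conclusion

Let $M=\Sigma^\infty X_+\wedge(\mathbb P^1)^{\wedge(-m)}$. Then $\chi(M)=\langle(-1)^m\rangle\chi(X)$. By Poincaré duality, the virtual 2-adic realization of $M$ is
$$H^n(m)+\sum_{q<n}(-1)^q\big(H^q(m)\oplus H^q(m)^\vee\big),\qquad H^q=H^q(X_{\bar k},\mathbb Q_2).$$
Each term of the last sum contains a stable hyperbolic lattice. Lemmas 8 and 9 therefore give a virtual $\Gamma$-set $Z'$ with
$$\kappa(M_{\text{ét}})=\kappa(Z'),\qquad sw_\ell(X)=sw(Z')\quad(\ell=2).$$

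The Euler characteristic of a finite étale scheme is its trace form. Trace forms generate $GW(k)$, since
$$\chi\big(\operatorname{Spec}k[x]/(x^2-a)\big)-2=\langle2a\rangle-\langle2\rangle.$$
So we may also choose a virtual $\Gamma$-set $Z$ with $\chi(Z)=\chi(M)$. Both $Z$ and $Z'$ have degree equal to the Euler number of $X$. By (12),
$$\epsilon(\chi(Z'))=\tau\kappa(Z')=\tau\kappa(M_{\text{ét}})=\epsilon(\chi(Z)).$$

For a finite $\Gamma$-set $T$, the element $\epsilon(\chi(T))$ is the image of the usual transfer class $[T]\in\mathbf h(\mathbb S)$, given by $B\Sigma_{|T|}\to\Omega^\infty\mathbb S$. Lemma 7(ii) now gives $[Z']=[Z]$ in $\mathbf h(\mathbb S)$.

The unit $\mathbb S\to ko$ sends $[T]$ to the class of the real permutation representation. The classes $w_1$ and $w_2$ factor through $\tau_{\le2}ko$. Hence $sw(Z')=sw(Z)$.

Finally, Serre's formula [Se] says that $sw(Z)=\widetilde w(\chi(Z))$. Combining these equalities,
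$$sw_\ell(X)=sw(Z')=sw(Z)=\widetilde w\big(\langle(-1)^m\rangle\chi(X)\big)$$
for $\ell=2$. By Lemma 6, (10) holds for every $\ell\ne p$. Together with Theorem B, this proves Theorem A. ∎
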